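\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,amsmath,enumerate}

\newtheorem{thm}[equation]{Theorem}
\numberwithin{equation}{section}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{defin}[equation]{Definition}

\def\on{\operatorname}
\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\E{{\mathbb E}}
\def\cA{{\mathcal A}}
\def\cL{{\mathcal L}}
\def\cO{{\mathcal O}}
\def\sV{{\mathsf V}}
\def\w{\wedge}
\def\s{\sigma}
\def\res{\on{res}}
\def\spn{\on{span}}
\def\tmf{\on{tmf}}
\def\TMF{\on{TMF}}

\begin{document}
\title[Optimal sections and immersions]{Optimal sections and immersions from obstruction theory of height two}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We solve the generalized vector field problem over real projective space for a set of cases of positive density, and we determine the largest real projective space which immerses in $\R^q$ for a set of $q$ of positive density. The answers involve the stems of the root invariants of powers of 2. The sections and immersions are constructed using an equivariant $v_2$-self-map. They are shown to be optimal using Adams operations and $ER(2)$, a close relative of $\TMF(3)$.
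\end{abstract}
\maketitle

\section{Introduction}\label{intro}
In \cite{DM}, Davis and Mahowald compute the $\tmf(3)$-homology of $P^\infty=RP^\infty$, with a view to applying $\TMF(3)$ in obstruction theory. There are two classical tests for such a theory. The generalized vector field problem asks for the maximal number $\spn(c\xi_n)$ of linearly independent sections of $c$ times the Hopf line bundle over $P^n$. The immersion problem asks when $P^n$ immerses in $\R^q$. The purpose of this paper is to show that obstruction theory of height 2 gives the exact answer in a positive proportion of cases.

Let $\alpha(n)$ be the number of 1's in the binary expansion of $n$. Following Astey \cite{As}, Davis \cite{Da} used $BP\langle2\rangle$ to prove nonimmersions which are typically in dimension about $2n-6\alpha(n)$. These were improved slightly, in certain families, using $\tmf$ in \cite{BDM} and $ER(2)$ in \cite{KW,KW2}. Milgram's general construction \cite{Mi} gives immersions only in dimension about $2n-\alpha(n)$. As far as we know, the exact answers in the literature, for either problem, cover sets of density zero.

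In Section \ref{mainsec} we state our results, Theorems \ref{spanthm} and \ref{immthm}, and deduce them from an existence theorem and a nonexistence theorem for axial maps. Here is a sample. Let $N$ be $2^e$ times an odd number, with $e$ large and $\alpha=\alpha(N)\equiv3$ mod 4. Unless the binary digits of $N$ are exceptional,
$$P^{N+2\alpha-5}\text{ immerses in }\R^{2N-2\alpha-6e+O(\log e)},$$
while $P^{N+2\alpha-4}$ does not immerse in $\R^{2N-2\alpha-21}$. Thus we find the exact position of a large jump in the immersion dimension.

In Section \ref{selfsec} we express the problem in terms of an Euler class in $(\Z/2\times\Z/2)$-equivariant stable homotopy. We combine the periodicity theorem of Burklund, Hausmann, Levy, and Meier \cite{BHLM} with Landweber's theorem \cite{La} on maps of spheres with involution. The first lets us trade each factor of 2 for six dimensions, and the second supplies the exact constant.

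In Section \ref{expsec} we prove a binomial expansion of Euler classes which does not require a complex orientation. This is the main new tool. In Section \ref{exsec} we apply it to one binary digit at a time and prove the existence theorem.

In Section \ref{obssec} we prove the nonexistence theorem. This rests on Davis's calculation and on the work of Kitchloo and Wilson on $ER(2)$.

We do not solve either problem in general. Our densities are positive but not explicit, and in one congruence class out of four we determine the answer only to within 1. The existence theorem depends on the preprint \cite{BHLM}, which in turn quotes forthcoming work of Burklund; what we need from it is stated as (F2) in Section \ref{selfsec}.

\section{The optimal sections and immersions}\label{mainsec}
Let $\nu(-)$ denote the exponent of 2. We often use Kummer's theorem that $\nu\binom{a+b}a$ is the number of carries in the binary addition of $a$ and $b$. For $t\ge0$, define $\rho(t)$ by
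$$\rho(4i)=8i-1,\quad\rho(4i+1)=8i+1,\quad\rho(4i+2)=8i+2,\quad\rho(4i+3)=8i+3.$$
For $t>0$ this is the stem of the root invariant of $2^t$ (\cite{MR}). Note that $\rho$ is increasing and $2t-3\le\rho(t)\le2t-1$.

Throughout, $n_1$ and $n_2$ are odd positive integers, and
\begin{equation}\label{params}
N_i=2^en_i,\qquad k=\nu\binom{N_1+N_2-1}{N_1},\qquad\mu=\nu(N_1+2k).
\end{equation}
Thus $k$ is the number of carries in $n_1+(n_2-1)$. If $n_1=n_2$, then $k=\alpha(N_1)-1$.

\begin{defin}{\rm An integer $m\ge0$ is a {\it break} for $(n_1,n_2)$ if both residues $n_i\bmod2^{m+2}$ lie in $[2^m,2^{m+1})$, or if both $n_i$ are less than $2^m$. The pair is {\it$M$-regular} if $n_1/2\le n_2\le2n_1$ and there is a break in $[l,\,l+M+l^{1/3}]$ for every integer $l\ge0$.}\end{defin}

We will see that the condition on breaks fails with probability tending to 0 as $M\to\infty$. Our two main results follow.

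\begin{thm}\label{spanthm} For every $M$ there is a constant $C$ with the following property. Suppose $(n_1,n_2)$ is $M$-regular, $e\ge C$, and $s$ is an integer with
\begin{equation}\label{range}2\mu+18\le s\le6e-6\log_2e-C.\end{equation}
Let $c=N_1+N_2-2k-s$ and $n=N_2+\rho(k)-1$. If $k\not\equiv3$ mod $4$, then
$$\spn(c\xi_n)=N_1+\rho(k).$$
If $k\equiv3$ mod $4$, the span is this number or the next. The pairs $(c,n)$ for which the span is thus determined exactly have positive lower density.\end{thm}

\begin{thm}\label{immthm} In the situation of Theorem \ref{spanthm}, suppose $N_1=N_2=N$, and let $\alpha=\alpha(N)$ and $q=2N-2\alpha+1-s$. If $\alpha\not\equiv0$ mod $4$, the largest real projective space which immerses in $\R^q$ is
$$P^{N+\rho(\alpha-1)-1}.$$
If $\alpha\equiv0$ mod $4$, it is this one or the next. The integers $q$ for which the answer is thus determined exactly have positive lower density.\end{thm}

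Call a triple $(A,B,c)$ {\it axial} if there is a map $S^{A-1}\times S^{B-1}\to S^{c-1}$ which is odd in each variable. This property is preserved by decreasing $A$ or $B$, or increasing $c$. The remaining sections prove the next two results.

\begin{thm}\label{exthm} For every $M$ there is a constant $C$ such that, if $(n_1,n_2)$ is $M$-regular and $e\ge C$, then $(N_1+\rho(k),\,N_2+\rho(k),\,c)$ is axial whenever
$$c\ge N_1+N_2-2k-6e+6\log_2e+C.$$\end{thm}

\begin{thm}\label{nonthm} Suppose $\mu+6\le2^{e-1}$ and $1\le c\le N_1+N_2-2k-2\mu-18$. Then $(A,\,N_2+\rho(k),\,c)$ is not axial, where
$$A=\begin{cases}N_1+2k&k\equiv0,1\ (4)\\ N_1+2k-1&k\equiv2,3\ (4).\end{cases}$$\end{thm}

\begin{proof}[Proof of Theorems \ref{spanthm} and \ref{immthm}]
If $c\xi_n$ has $A$ independent sections, then $(A,n+1,c)$ is axial, and the converse holds if $n<2(c-A)$ (\cite{Lam}). For $q>n$, $P^n$ immerses in $\R^q$ if and only if $(n+1,n+1,q+1)$ is axial (\cite{AGJ}). Since $k\le\log_2(3n_i)$, these inequalities hold in our cases when $e$ is large. The number $A$ in \ref{nonthm} is $N_1+\rho(k)+1$ if $k\not\equiv3$ mod 4, and is $N_1+\rho(k)+2$ otherwise. Hence everything except the density statements follows from \ref{exthm} and \ref{nonthm}.

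Choose odd numbers $n_1,n_2<2^T$ at random, either independently or subject to $n_1=n_2$. The interval $[l,l+M+l^{1/3}]$ either contains an integer $m\ge T$, which is a break, or contains at least $(M+l^{1/3}-2)/2$ integers $m\in[1,T-2]$ spaced two apart. These are breaks independently, each with probability at least $1/16$. So the condition on breaks fails with probability at most
$$\sum_{l\ge0}(15/16)^{(M+l^{1/3}-2)/2},$$
which tends to 0 as $M\to\infty$.

Fix $M$ so that this sum is less than $1/8$. Then at least $1/8$ of the pairs are $M$-regular and have both $n_i\ge2^{T-1}$. For $1\le i\le4$, adding $2^{T+1}(2^i-1)$ to both members of such a pair gives an $(M+5)$-regular pair and increases $k$ by $i$. Thus, for all large $T$, a fixed positive fraction of the pairs below $2^{T+5}$ are $(M+5)$-regular with $k\equiv2$ mod 4. For these, $\mu=2$. Take $s=22$ and fix $e$ large enough for (\ref{range}).

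Distinct pairs give distinct $(c,n)$, because $\spn(c\xi_n)+n+1-c=6k+18$ recovers $k$, and then $N_1$ and $N_2$. Similarly distinct $N$ give distinct $q$: if $P^n$ is the largest projective space immersing in $\R^q$, then $2n-q=6\alpha+11$. Positive lower density follows.
\end{proof}

\section{Euler classes and a periodic self-map}\label{selfsec}
Let $V=\Z/2\times\Z/2$. Let $\s_1$, $\s_2$, and $\s_3=\s_1\otimes\s_2$ be its nontrivial real characters, with kernels $H_i$, and let $\s=\s_1+\s_2+\s_3$. Spectra are localized at 2, and $\pi_\star$ denotes $RO(V)$-graded homotopy. Let $a_i\in\pi_{-\s_i}S^0$ be the Euler classes and $a=a_1a_2a_3$. We suppress the units which arise from permuting representation spheres. They do not affect vanishing or divisibility, and they are trivial for complex representations.

Let $X=S(A\s_1)\times S(B\s_2)$ and $W=c\s_3-A\s_1-B\s_2$. The triple $(A,B,c)$ is axial when the bundle $c\s_3$ over $X/V$ has a nowhere-zero section. If $\dim X<2(c-1)$, this is equivalent to the vanishing of its stable cohomotopy Euler class (\cite{Cr}). For $c>0$ that class vanishes on the 4-fold cover $X$, so it may be tested 2-locally. By Atiyah duality it lies in $\pi_{-2}(X_+\w S^W)_{hV}$, which maps to $\pi_{-2}(S^W)_{hV}$. This map is an isomorphism when the {\it stem}
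$$d=A+B-c-2$$
is less than $\min(A,B)-1$.

Write $\omega_{A,B}$ for the image of the Euler class when $c=0$, and put $\omega_{A,B}=0$ if $A\le0$ or $B\le0$. Then $a_1\omega_{A+1,B}=\omega_{A,B}=a_2\omega_{A,B+1}$, and we have shown that
\begin{equation}\label{crit}
(A,B,c)\text{ is axial if }a_3^c\omega_{A,B}=0\text{ and }d<\min(A,B,c)-2.
\end{equation}

We will use the following three facts.
\begin{enumerate}
\item[(F1)] (\cite{La}; see also \cite{MR}.) For $t\ge1$ there is a stable $\Z/2$-map $\lambda_t:S^{\rho(t)\s_1}\to S^0$ of degree $2^t$ on fixed points. Here $\Z/2=V/H_1$.
\item[(F2)] (\cite[1.3, 1.10, 1.11]{BHLM}.) There is a finite $V$-spectrum $F$ such that $\Phi^KF$ has type $\on{rank}(V/K)$ for every $K\le V$. Every such $F$ has, for some $Q>0$, a self-map $S^{2Q\s}\w F\to F$ which is a $v_{\on{rank}(V/K)}$-self-map of exponent $Q$ on each $\Phi^KF$. We use only that it acts on $H_*(\Phi^VF;\Q)$ as $2^Q$, up to a 2-local unit.
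\item[(F3)] (\cite[1.5]{Bu}.) If the cofiber of a map $I\to S^0$ of $V$-spectra has a unital multiplication, then the cofiber of $I^{\w m}\to S^0$ is an $E_2$-ring for $m\ge3$.
\end{enumerate}

\begin{prop}\label{data} There are integers $j\ge0$ and $Q>0$ with $4\mid Q$, a finite $E_2$-ring $V$-spectrum $R$ with dual $DR$, and classes $\theta\in\pi_{2Q\s}R$ and $f\in\pi_{-j\s}DR$ such that
\begin{enumerate}[(a)]
\item $\theta a^{2Q}=2^Q$;
\item the dual $DR\to S^0$ of the unit sends $f$ to $a^j$;
\item for $i=1,2$ and all $t\ge0$, the class $2^ta_if$ is divisible by $a_i^{\rho(t)+1+j}$.
\end{enumerate}\end{prop}

\begin{proof} Take $F$ as in (F2). Let $I$ be the fiber of $S^0\to F\w DF$, and let $R^{(m)}$ be the cofiber of $I^{\w m}\to S^0$. Each $R^{(m)}$ generates the same thick ideal as $F$, so its geometric fixed points have the same types. There is a cofibration
$$\on{colim}_mDR^{(m)}\to S^0\to\cL,$$
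where $\cL$ is the finite localization away from $F$. Thus $\Phi^V\cL\simeq*$ and each $\Phi^{H_i}\cL$ is rational. We will take $R=R^{(m)}$ for a large $m\ge3$.

We first construct $f$. Put $\lambda_0=a_1$, and choose $\lambda_{4i+2}=\lambda_{4i+1}\lambda_1$. When $\rho(t)$ is odd, the underlying map of $\lambda_t$ equals its own negative. So the underlying map of every $\lambda_t$ is killed by 2. Let $\beta\in\pi_0S^0$ be the transfer of 1 from $H_1$. Then $\beta a_1=0$ and $\beta^2=2\beta$, and Frobenius reciprocity gives $\beta^2\lambda_t=0$. For $t\ge1$, the element $2^t-\lambda_ta_1^{\rho(t)}$ of the Burnside ring of $V/H_1$ has fixed-point degree 0, so it is a multiple of $\beta$. Hence
\begin{equation}\label{land}2^ta_1=\lambda_ta_1^{\rho(t)+1}\qquad(t\ge0).\end{equation}

Let $G_r$ be the fiber of $\beta^r:S^0\to S^0$, and lift $a_1$ and $\lambda_t$ to classes $\tilde a$ and $\tilde\lambda_t$ in $\pi_\star G_2$. The difference $\lambda_t\tilde a-a_1\tilde\lambda_t$ comes from $S^{-1}$. There is a map $G_2\to G_3$ over $S^0$ which is $\beta$ on $S^{-1}$, so in $\pi_\star G_3$ this difference is killed by $a_1$. Thus $g=a_1\tilde a\in\pi_\star G_3$ is a lift of $a_1^2$, and every $\lambda_tg$ is divisible by $a_1^2$.

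The spectrum $DG_3\w\cL[(a_2a_3)^{-1}]$ is contractible. Indeed, $a_2a_3$ is zero on the geometric fixed points for $1$, $H_2$, and $H_3$; the spectrum $\Phi^{H_1}G_3$ is torsion; and $\Phi^V\cL\simeq*$. So, for large $j$ and $m$, the map $(a_2a_3)^j:G_3\to S^{j(\s_2+\s_3)}$ lifts to $DR^{(m)}\w S^{j(\s_2+\s_3)}$. Apply this lift to $a_1^{j-2}g$. We obtain a lift $f_1\in\pi_\star DR^{(m)}$ of $a^j$ such that every $\lambda_tf_1$ is divisible by $a_1^j$. By (\ref{land}), $f_1$ satisfies (c) for $i=1$.

By symmetry there is a lift $f_2$ satisfying (c) for $i=2$. Their difference comes from $\pi_\star\cL$, and $\cL[a^{-1}]\simeq*$. So they agree after multiplying by a power of $a$ and increasing $m$. These operations preserve (b) and (c), with $j$ increased accordingly. This defines $f$ and $R$.

It remains to prove (a). Apply (F2) to $R$ and evaluate the self-map on the unit. After rescaling by a unit, we get $\theta_0\in\pi_{2Q_0\s}R$ such that $x=\theta_0a^{2Q_0}-2^{Q_0}$ vanishes in $\pi_0R\otimes\Q=\pi_0\Phi^VR\otimes\Q$. The ring $\pi_0R$ is commutative and finitely generated over $\Z_{(2)}$, so some power of the torsion element $x$ is an idempotent $\iota$. On the factor cut out by $1-\iota$, $x$ is nilpotent and torsion. On the finite factor cut out by $\iota$, 2 is nilpotent. Therefore $\theta=((1-\iota)\theta_0)^{2^r}$ satisfies (a), with $Q=2^rQ_0$, for large $r$.
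\end{proof}

\section{A binomial expansion of Euler classes}\label{expsec}
In a complex-oriented theory, powers of the Euler class of $\s_3$ can be expanded in terms of those of $\s_1$ and $\s_2$, with binomial coefficients. In this section we show that enough of this survives in stable homotopy.

From now on we regard $V$-spectra as spectra with $V$-action, so that $\pi_\star$ means homotopy fixed points. We replace $R$ by its connective cover. The class $\theta$ and the relation \ref{data}(a) lift to it, since $S^{2Q\s}$ and $S^0$ are connective. Let $Y$ be the $R$-module given by smashing the original $DR$ with $S^{j\s}$, so that $f\in\pi_0Y$. Choose $h\ge0$ so that the underlying homotopy of $Y$ vanishes below degree $-h$.

A {\it term} is a quadruple of integers $(t;A,B,c)$ with $t\ge0$. Its stem is $d=A+B-c-2$. If $c\ge0$, its {\it class} is
$$2^tf\,a_3^c\,\omega_{A,B}\in\pi_{-2}(Y\w S^W)_{hV}.$$
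If $t\ge Q$, its {\it shift} is $(t-Q;A-2Q,B-2Q,c+2Q)$. By \ref{data}(a), the class of a term is $\theta$ times the class of its shift. Shifting as often as possible gives the {\it reduced form}. We say that a term {\it vanishes} if its reduced form has $c<0$ or has class 0. (The first alternative is only a convenience, and never occurs in our application.) By \ref{data}(b),
\begin{equation}\label{start}
a_3^c\omega_{A,B}=0\quad\text{if }c\ge j\text{ and }(0;A+j,B+j,c-j)\text{ vanishes.}
\end{equation}

\begin{thm}\label{rules} There is a constant $D$ such that a term $(t;A,B,c)$ of stem $d$ vanishes in each of the following cases.
\begin{enumerate}[(a)]
\item $A\le\rho(t)+j$ or $B\le\rho(t)+j$.
\item $d-6t\le-D$.
\item For some $L\ge0$ we have $d-6t\le6L-D$ and $c+2t\ge2^L+D$, and for every $0\le J\le2^L$ the term
$$\Bigl(t+\nu\tbinom{2^L}J;\ A-J,\ B-2^L+J,\ c-2^L\Bigr)$$
vanishes. We call these terms its $L$-children.
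\end{enumerate}\end{thm}

The rest of this section proves this theorem. Put $p=2^Q$. For $i\ge1$, let $R_i=\tau_{<6Qi}R$. Let $\cA_i$ be the part of $\pi_\star R_i$ graded by complex virtual representations. It is a commutative ring, and there are ring maps $\res:\cA_{i+1}\to\cA_i$.

The pairing $R\w Y\to Y$ induces $R_i\w Y\to\tau_{<6Qi-h}Y$. So the product of $x\in\cA_i$ with a class $y$ in the homotopy of $(Y\w S^W)_{hV}$ is again such a class, provided the stem of the product is less than $6Qi-h$.

\begin{lem}\label{tower} There are additive maps $\sV:\cA_i\to\cA_{i+1}$ with
$$\sV\res=p,\qquad\res\sV=p,\qquad\sV(x)x'=\sV(x\res x'),\qquad\sV(x)y=\theta\,(x\,a^{2Q}y),$$
the last whenever the left side is defined. The kernel of $\res$ has square zero and is killed by $p$. Every $p$th power in $\cA_i$ lifts to $\cA_{i+1}$.\end{lem}

\begin{proof} Since $2Q\s$ has dimension $6Q$, multiplication by $\theta$ induces a map $S^{2Q\s}\w R_i\to R_{i+1}$. Let $\sV$ be its composite with $a^{2Q}$. The four formulas hold before truncation. They persist because a map to an $n$-truncated object is unaffected by a change of source whose fiber is $n$-connected; for the last two, apply this before composing with $a^{2Q}$.

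The fiber $M_i$ of $R_{i+1}\to R_i$ lies in degrees $[6Qi,6Q(i+1))$. For connectivity reasons, the product $M_i\w M_i\to R_{i+1}$ and the map $\theta:S^{2Q\s}\w M_i\to M_i$ are null. The latter implies that $p$ kills $\pi_\star M_i$. Also $R_{i+1}\to R_i$ is a square-zero extension (\cite[\S7.4.1]{Lu}), so the boundary map $\delta:\cA_i\to\pi_{\star-1}M_i$ is a derivation. Hence $\delta(x^p)=px^{p-1}\delta(x)=0$.
\end{proof}

The proof of the next lemma imitates the ghost map for Witt vectors.

\begin{lem}\label{lucas} There is a constant $L_0$ such that, if $i\ge1$ and $L\ge Qi+L_0$, then in $\cA_i$
$$a_3^{2^L}=\sum_Jm_J\,\sV^{r_J}\bigl(u_J\,a_1^Ja_2^{2^L-J}\bigr).$$
Here $J$ runs over some even integers in $[0,2^L]$, $0\le r_J<i$, the class $u_J\in\cA_{i-r_J}$ has a grading of virtual dimension $0$, and $m_J$ is an integer with $\nu(m_J)+Qr_J=\nu\binom{2^L}J$.\end{lem}

\begin{proof} For a large power of two $n=2^b$, the bundles $n(\s_1-\s_3)$ and $n(\s_2-\s_3)$ are trivial on the $6Q$-skeleton of $BV$. They therefore have Thom classes $u_1$ and $u_1'$ in the theory $\tau_{<6Q}S^0$, over all of $BV$. The classes $X_1=u_1a_1^n$, $Y_1=u_1'a_2^n$, and $a_3^n$ have the same grading.

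The element $X_1+Y_1-a_3^n$ is zero in mod 2 cohomology. It is then zero in $H^n(BV;\Z)$, since that group is killed by 2. The kernel of the map from $\tau_{<6Q}S^0$-cohomology to integral cohomology is a nilpotent torsion ideal. So there is $s_0\ge Q$ with
\begin{equation}\label{base}(X_1+Y_1)^{2^s}=a_3^{2^{b+s}}\qquad(s\ge s_0).\end{equation}
Map these classes to $\cA_1$. By \ref{tower}, we can choose $u_l,u_l'\in\cA_l$ with $\res u_{l+1}=u_l^p$ and $\res u_{l+1}'=(u_l')^p$. Put $X_l=u_la_1^{np^{l-1}}$ and $Y_l=u_l'a_2^{np^{l-1}}$.

Let $\mathsf X$ and $\mathsf Y$ be indeterminates. Say that a monomial $z$ in them has {\it level $l$} if it is a $p^{l-1}$th power. Then let $z_l\in\cA_l$ be obtained by substituting $X_l$ and $Y_l$ for $\mathsf X^{p^{l-1}}$ and $\mathsf Y^{p^{l-1}}$. Let $W_i\subset\Z[\mathsf X,\mathsf Y]$ be the subring spanned by the elements $p^{i-l}z$, where $z$ has level $l$ and $1\le l\le i$. Define
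$$\phi_i:W_i\to\cA_i,\qquad\phi_i(p^{i-l}z)=\sV^{i-l}(z_l).$$
If $z$ also has level $l+1\le i$, then $\sV(z_l)=\sV\res(z_{l+1})=pz_{l+1}$. So $\phi_i$ is well defined. For $z$ of level $l$ and $z'$ of level $l'\ge l$, Lemma \ref{tower} gives
$$\sV^{i-l}(z_l)\,\sV^{i-l'}(z'_{l'})=p^{i-l'}\sV^{i-l}((zz')_l),$$
so $\phi_i$ is a ring map. Also $W_{i+1}\subset W_i$ and $\res\phi_{i+1}=\phi_i$.

If $s\ge Qi$, then $(\mathsf X+\mathsf Y)^{2^s}\in W_i$. Indeed, for $0<m<2^s$ the monomial $\mathsf X^m\mathsf Y^{2^s-m}$ has level $l=\min(i,1+\lfloor\nu(m)/Q\rfloor)$, and its coefficient has exponent $s-\nu(m)\ge Q(i-l)$. The two extreme monomials have level $i$.

We claim that $\phi_i((\mathsf X+\mathsf Y)^{2^s})=a_3^{2^{b+s}}$ whenever $s\ge Qi+s_0$. For $i=1$ this is (\ref{base}). Assume it for $i$, and let $s\ge Qi+s_0\ge Q(i+1)$. Then $\phi_{i+1}((\mathsf X+\mathsf Y)^{2^s})$ and $a_3^{2^{b+s}}$ differ by an element of $\ker(\res)$. By \ref{tower}, their $p$th powers are equal, which is the claim for $i+1$.

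Now expand $(\mathsf X+\mathsf Y)^{2^s}$, take $L_0=b+s_0$, and use $\nu\binom{2^s}m=\nu\binom{2^{b+s}}{2^bm}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{rules}] Take $D>6(L_0+2Q)+h$. The hypotheses are unchanged by shifting, since $4\mid Q$. So we may assume $t<Q$ and $c\ge0$.

(a) Suppose $A\le\rho(t)+j$. By \ref{data}(c), $2^tf\omega_{A,B}=2^ta_1f\omega_{A+1,B}$ is a multiple of $\omega_{A-\rho(t)-j,B}=0$. The other case is the same.

(b) Here $d<-h$, so the class lies in a zero group.

(c) Let $i=\lfloor(L-L_0)/Q\rfloor$. The hypotheses give $c\ge2^L$ and $d<6Qi-h$. If $i\le0$, the class lies in a zero group. Otherwise write it as $a_3^{2^L}y$, where $y=2^tfa_3^{c-2^L}\omega_{A,B}$. By \ref{lucas} and \ref{tower}, it equals
$$\sum_J\theta^{r_J}u_J\cdot\bigl(m_J\,a_1^Ja_2^{2^L-J}a^{2Qr_J}y\bigr).$$
The class in parentheses is an odd multiple of the class of the $J$th child, shifted $r_J$ times. That is a multiple of the class of the reduced form of the child. All these terms have last entry $\ge0$, so each summand is 0.
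\end{proof}

\section{Existence of the axial maps}\label{exsec}
In this section we prove Theorem \ref{exthm}. Fix $M$ and an $M$-regular pair. The constants $C_0,C_1,\ldots$ depend only on $M$, and $e$ is large in terms of them.

We begin with the consequence of regularity that we need.

\begin{lem}\label{carry} There is a constant $C_0$ such that, if $l\ge0$, $|p_i|\le2^{e+l}$, and $p_i\le N_i$ for $i=1,2$, then the addition $(N_1-p_1)+(N_2-p_2)$ has at least $k-l-C_0$ carries.\end{lem}

\begin{proof} Let $g=M+\lfloor l^{1/3}\rfloor$, and choose a break $m\in[l,l+g]$. Let $k'$ be the number of carries in $\lfloor n_1/2^{m+2}\rfloor+\lfloor n_2/2^{m+2}\rfloor$. By the definition of a break, $\lfloor(N_i-p_i)/2^{e+m+2}\rfloor=\lfloor n_i/2^{m+2}\rfloor$. An incoming carry cannot decrease the number of carries, so our addition has at least $k'$ of them.

In $n_1+(n_2-1)$ there is no carry out of position $m'+1$ for any break $m'$. There are at least $\lfloor l/(g+1)\rfloor$ breaks in $[0,l]$. Hence
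$$k-k'\le m+2-\lfloor l/(g+1)\rfloor\le l+\bigl(g+2-\lfloor l/(g+1)\rfloor\bigr),$$
and the expression in parentheses is bounded above independently of $l$.
\end{proof}

Let $K=\lceil\log_2e\rceil+C_1$ and $s=6(e-K)-C_2$, with $C_1$ and $C_2$ to be chosen below. We have $K\le e-2$ and $s\ge0$, since $e$ is large. We will show that the term
\begin{equation}\label{root}\bigl(0;\ N_1+\rho(k)+j,\ N_2+\rho(k)+j,\ N_1+N_2-2k-s-j\bigr)\end{equation}
vanishes. Its stem satisfies $d\le6k+s+3j$. Since $k\le\log_2(3n_i)$, the range condition in (\ref{crit}) holds, and so Theorem \ref{exthm} will follow from (\ref{start}) and (\ref{crit}).

Let $c_0=N_1+N_2-2^K$. Starting from (\ref{root}), form the $L$-children successively for the powers $2^L$ in the binary expansion of $c_0$, beginning with the largest. Consider a descendant, and let $2^L$ be the next power to be used. If none remains, put $L=K-1$. Let
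$$r=2^K+(c_0\bmod2^{L+1}).$$
Then $r\le2^{L+1}$, with equality if $L<e$, because the digits of $c_0$ in positions $K$ through $e-1$ are all 1. The descendant has stem $d$, and has the form
\begin{equation}\label{desc}\bigl(t;\ p_1+\rho(k)+j,\ p_2+\rho(k)+j,\ r-2k-s-j\bigr),\qquad p_1+p_2=r.\end{equation}
Here $N_1-p_1=\sum J_i$ and $t=\sum\nu\binom{2^{L_i}}{J_i}$, where the sums are over the powers already used. These powers are distinct, so $\sum\nu(2^{L_i}!)=\nu((\sum2^{L_i})!)$. Also $\prod J_i!$ divides $(\sum J_i)!$, and similarly for the complementary indices. Therefore
\begin{equation}\label{kum}t\ge\text{the number of carries in }(N_1-p_1)+(N_2-p_2).\end{equation}

\begin{lem}\label{deficit} If the term (\ref{desc}) does not satisfy \ref{rules}(a), then
$$k-t\le L-e+C_0+2.$$\end{lem}

\begin{proof} The hypothesis says that $p_i>\rho(t)-\rho(k)$ for $i=1,2$. So both $p_i$ are positive if $t\ge k$, and both exceed $-2(k-t)-2$ if $t<k$. Let $l\ge0$ be minimal with $|p_1|,|p_2|\le2^{e+l}$. By (\ref{kum}) and \ref{carry}, $k-t\le l+C_0$. Since $p_1+p_2=r$, we get
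$$|p_i|\le r+2l+2C_0+2\le r+2^{e+l-2}.$$
If $l\ge1$, minimality gives $r>2^{e+l-2}$, and so $l\le L-e+2$. This proves the lemma when $L\ge e-2$.

Suppose $L\le e-3$. Then $l=0$, $r=2^{L+1}$, and $|p_i|<2^e$. If $p_1\le0$, then $p_2>0$, and the parts of $N_1-p_1$ and $N_2-p_2$ in positions $\ge e$ are $n_1$ and $n_2-1$. This gives $t\ge k$, and hence $p_1>0$, a contradiction. The same argument applies to $p_2$: since the $n_i$ are odd, the three additions $n_1+(n_2-1)$, $(n_1-1)+n_2$, and $(n_1-1)+(n_2-1)$ all have $k$ carries.

Thus $0<p_i<2^{L+1}$. Now both numbers $N_i-p_i$ have digit 1 in positions $L+1$ through $e-1$, and their parts in positions $\ge e$ are $n_i-1$. So $t\ge k+e-L-1$.
\end{proof}

\begin{lem}\label{room} There is a constant $C_3$ such that $(c_0\bmod2^L)\ge2(L-e)-C_3$ for each power $2^L$ in the binary expansion of $c_0$.\end{lem}

\begin{proof} We may assume $L-e$ is large. Then there is a break $m$ with $(L-e)/2\le m\le L-e-3$. Since $n_1+n_2\ge2^{L-e}$, the $n_i$ are not both less than $2^m$. Hence $(n_1+n_2)\bmod2^{m+2}$ is at least $2^{m+1}$. It follows that $(c_0\bmod2^L)\ge2^{e+m+1}-2^K\ge2^{(L-e)/2}$.
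\end{proof}

\begin{proof}[Proof of Theorem \ref{exthm}] Take $C_2=3j+6(C_0+2)+D$. Choose $C_1$ so that
$$2^K\ge6e+2(C_0+2)+C_3+j+D.$$
We show that every descendant (\ref{desc}) vanishes, by induction on the number of powers still to be used. If it satisfies \ref{rules}(a), we are done. Otherwise \ref{deficit} gives
$$d-6t\le6(k-t)+s+3j\le6(L-K)-D.$$
If no power remains, then $L=K-1$ and \ref{rules}(b) applies.

If $2^L$ is the next power, the displayed inequality gives the first condition of \ref{rules}(c). For the second, let $c=r-2k-s-j$. By \ref{deficit} and \ref{room},
\begin{align*}c+2t-2^L&=2^K+(c_0\bmod2^L)-2(k-t)-s-j\\
&\ge2^K-C_3-2(C_0+2)-6e-j\ \ge\ D.\end{align*}
The $L$-children vanish by induction, so \ref{rules}(c) applies. In particular (\ref{root}) vanishes.
\end{proof}

\section{Obstructions related to $\TMF(3)$}\label{obssec}
In this section we prove Theorem \ref{nonthm}. The $BP$-cohomology Euler class by itself misses the threshold by one or two dimensions. We recover these using an Adams operation when $k\equiv0,1$ mod 4, and using $ER(2)$ when $k\equiv2,3$ mod 4. Recall from \cite{HM} that $\tmf_1(3)$, with its involution and with $\bar a_3$ inverted, is a form of the Real Johnson--Wilson spectrum $E_{\R}(2)$. So $\TMF(3)$ is a localization of a form of $ER(2)$. We work with $ER(2)$ because the computation we need has been made there.

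Let $F$ now denote the 2-typical formal group law over $\Z_2[[v_1]]$ with $v_2=1$ and $v_i=0$ for $i>2$. Write $[2](y)=y\langle2\rangle(y)$. Let $\cO$ be the ring classifying Drinfeld level 2 structures $(x,y)$ on $F$, and let $z=x+_Fy$. By \cite[4.3]{Dr}, $\cO$ is a regular local ring with parameters $x$ and $y$, and $\langle2\rangle(T)$ is a unit times $(T-x)(T-y)(T-z)$. Setting $T=0$ shows that 2 is a unit times $xyz$. Hence
$$\cO=\Z_2[[x,y]]/(2-g),\qquad g=\gamma xyz,\qquad z=x+uy,$$
for some units $u,\gamma\in\Z_2[[x,y]]$.

The following is a version of the main calculation of \cite{Da}. We include a short proof.

\begin{lem}\label{davis} Suppose $n,s\ge0$, $0\le a-s\le n+s$, and $\nu\binom{n+s}{a-s}\le s$. Let $b=n-a+3s$. Then $z^n\notin(x^{a+1},y^{b+1})$ in $\cO$.\end{lem}

\begin{proof} We use induction on $s$. Define
$$\Lambda(\phi)=\sum_{i\ge0}2^{-i-1}\on{coef}(x^ay^b,\ \phi g^i)\in\Q_2/\Z_2.$$
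This is a finite sum. It kills the multiples of $2-g$, $x^{a+1}$, and $y^{b+1}$.

The $i$th summand of $\Lambda(z^n)$ is $2^{-i-1}$ times a $\Z_2$-linear combination of the numbers $\binom{n+i}m$ with $m\le a-i$ and $n+i-m\le b-i$. For $i>s$ there are none. For $i=s$ it is a unit times $2^{-s-1}\binom{n+s}{a-s}$, which is nonzero in $\Q_2/\Z_2$.

If, for all $i<s$, all these numbers have exponent greater than $i$, then $\Lambda(z^n)\ne0$. Otherwise $\nu\binom{n+i}m\le i$ for one of them. By induction, $z^n$ is then not in $(x^{m+i+1},y^{n+2i-m+1})$, and this ideal contains $(x^{a+1},y^{b+1})$.
\end{proof}

\begin{prop}\label{adams} Suppose $(2a,2b,2n)$ is axial, and let $\delta=\nu(3^a-1)\le b$. Then $z^n\in(x^{a+1},y^{b-\delta})$ in $\cO$.\end{prop}

\begin{proof} Extend the axial map radially in the first variable and take homotopy orbits. This gives a map of Thom spaces
$$(P^\infty\times P^{2b-1})^{2a\s_1}\to BV^{2n\s_3}.$$
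The $BP$ Thom class of the target pulls back to $\phi$ times that of the source, where $\phi$ has degree $2n-2a$ in $BP^*[[x,y]]/([2](x),[2](y),y^b)$. Restricting to the zero section gives $z^n=\phi x^a$.

Now restrict to a point of $P^\infty$. The source becomes $\Sigma^{2a}P^{2b-1}_+$, and $\phi$ becomes $\phi_0=\phi|_{x=0}$. The stable Adams operation $\psi^3$ acts on $\pi_{2i}BP$ by $3^i$ and sends $y$ to $[3](y)/3=y/3$. So it multiplies $\phi_0$ by $3^{a-n}$. It multiplies the restricted Thom class of the target by $([3](y)/3y)^n$, which is $3^{-n}$ modulo $\langle2\rangle(y)$. Hence $(3^a-1)\phi_0\in(y^b)$ in the ring $\Z_2[[v_1,y]]/\langle2\rangle(y)$.

This ring is regular with parameters $v_1$ and $y$, and in it the prime $y$ divides 2 exactly once. So $\phi_0\in(y^{b-\delta})$ there. Therefore $\phi\in(x,y^{b-\delta})$ in $\cO$.
\end{proof}

Let $\E=E_{\R}(2)$, and let $\epsilon$ be the sign representation of its conjugation group. For a space $X$ with involution, write $\E(X)=\bigoplus_i\E^{i(1+\epsilon)}(X)$. The theory $\E$ is Real oriented, $\E(pt)=\Z_{(2)}[v_1,v_2^{\pm1}]$, and the Euler class of $7\epsilon$ is zero (\cite{HK}). The last fact and the Gysin sequence show that
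\begin{equation}\label{seven}\E(X)\to\E(X\times S(7\epsilon))\quad\text{is injective.}\end{equation}

If the involution is trivial, periodicity identifies $\E(X)$ with $ER(2)^{16*}(X)$. Kitchloo and Wilson \cite{KW} show that, for $m\equiv1,2,5,6$ mod 8, there is an algebraic surjection $ER(2)^{16*}(P^{2m})\to E(2)^{16*}(P^{2m+2})$. In our notation it is a map of $\E(pt)$-algebras
\begin{equation}\label{KWmap}\E(P^{2m})\to\E(pt)[x]/([2](x),x^{m+2})\end{equation}
sending the Real Euler class of $\xi\otimes\C$ to $x$.

\begin{prop}\label{real} Suppose $a\equiv2,3$ mod $4$ and $(2a-1,\,2b+6,\,2n-6)$ is axial. Then $z^n\in(x^{a+1},y^b)$ in $\cO$.\end{prop}

\begin{proof} The quotient of $P^{2n-7}\times S(7\epsilon)$ by the free involution has dimension $2n-1$. So $n\xi\otimes\C$ has a nowhere-zero equivariant section over this product. By (\ref{seven}), its Euler class vanishes on $P^{2n-7}$. Pulling back by the axial map, we find that $z^n=0$ in $\E(P^{2a-2}\times P^{2b+5})$. Here $x$ and $y$ are the Real Euler classes from the two factors, and $z=x+_Fy$.

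Let $Z=S(\C^b)/\pm1$, with the conjugation involution. The quotient of $Z\times S(7\epsilon)$ has dimension $2b+5$. So the Hopf line bundle on $Z\times S(7\epsilon)$ is induced by an equivariant map to $P^{2b+5}$ with trivial involution. Using (\ref{seven}) again, $z^n=0$ in $\E(P^{2a-2}\times Z)$.

Now $Z$ is the circle bundle of the square of the tautological Real line bundle over $CP^{b-1}$. The Gysin sequence shows that $z^n=0$ in $\E(P^{2a-2})[y]/([2](y),y^b)$. Apply (\ref{KWmap}) with $m=a-1$, and then map to $\cO/(x^{a+1},y^b)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{nonthm}] Let
$$w=\mu+6,\qquad a=\tfrac12N_1+k,\qquad n=\tfrac12(N_1+N_2)-k-w,\qquad b_0=\tfrac12N_2+k-w.$$
Since $1\le w\le2^{e-1}$, the addition $\frac12N_1+(\frac12N_2-w)$ has exactly $k$ carries. That is, $\nu\binom{n+k}{a-k}=k$. By \ref{davis} with $s=k$,
\begin{equation}\label{notin}z^n\notin(x^{a+1},y^{b_0+1}).\end{equation}
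Suppose the triple in the theorem is axial. It has $c\le2n-6$ and middle entry at least $N_2+2k-3$.

If $k\equiv0,1$ mod 4, then $A=2a$. Apply \ref{adams} with $b=\frac12N_2+k-2$. We have $\delta\le\nu(a)+2=\mu+1$, so $b-\delta\ge b_0+1$. This contradicts (\ref{notin}).

If $k\equiv2,3$ mod 4, then $A=2a-1$ and $a\equiv2,3$ mod 4. Apply \ref{real} with $b=b_0+1$, which is allowed because $2b+6\le N_2+2k-3$. This again contradicts (\ref{notin}).
\end{proof}

\end{document}
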